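\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\od{{\mathrm{od}}}
\newcommand\dg{{\mathrm{d}}}
\newcommand\jx{\langle x\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The cubic Schr\"odinger equation with arbitrary initial value]{Classical solutions of the focusing cubic Schr\"odinger equation with a Dirac mass, or any tempered distribution, as initial value}
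\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every tempered distribution is the initial value of infinitely many global solutions of $iu_t+u_{xx}+2|u|^2u=0$ on the line. For $t>0$ these solutions are smooth and grow at most polynomially in $x$, and both $u$ and $|u|^2u$ stay bounded in $\mathcal S'(\mathbb R)$. For the Dirac mass, Kenig, Ponce and Vega proved that there is either no solution or more than one. Our result decides this alternative in the focusing case. For an initial value in $H^s(\mathbb R)$ with $s<-\frac12$, we also obtain infinitely many solutions which are continuous into $H^s(\mathbb R)$ and smooth for $t>0$.
\end{abstract}

\maketitle

\section{Introduction} \label{sIntro}

The purpose of this article is to solve the focusing cubic Schr\"odinger equation on the line,
\begin{equation} \label{NLS}
iu_t+u_{xx}+2|u|^2u=0,
\end{equation}
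with an arbitrary initial value $u_0\in\cS'(\R)$. The solutions are global and of class $C^\infty$ for $t>0$. The equation therefore holds pointwise, and the cubic term is not renormalized in any way. For each $u_0$ we find infinitely many such solutions. (Since all initial values are allowed, the coefficient $2$ can be replaced by any positive number.)

The result bears on three questions. The first concerns the Dirac mass, which is invariant under the scaling of~\eqref{NLS}. Kenig, Ponce and Vega~\cite{KPV} considered the weak solutions such that
\begin{equation} \label{fKPV}
u,\ |u|^2u\in L^\infty([0,\infty),\cS'(\R)),\qquad \lim_{t\downarrow0}u(t)=\delta ,
\end{equation}
and proved that {\it either there is no such solution, or there is more than one}. Indeed, a unique solution would be invariant under Galilean transformations, hence of the form
\begin{equation} \label{fSS}
\frac{a}{\sqrt{4\pi it}}\exp\Bigl(i\frac{x^2}{4t}+i\frac{|a|^2}{2\pi}\log t\Bigr),
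\end{equation}
and for $a\ne0$ this function has no limit as $t\downarrow0$. The argument does not say which of the two possibilities occurs, and as far as we know this has remained undecided. Later work avoids the difficulty by lowering the power of the nonlinearity~\cite{Kita,BanicaV} or by renormalizing the phase~\cite{BanicaV,BravinV}; see~\cite{DMV} for a recent account. Guti\'errez and Vega~\cite{GutierrezV} obtained a similar alternative for the principal value of $1/x$. We show that solutions exist for both initial values.

The second question is existence below the critical regularity. Equation~\eqref{NLS} is globally well posed in $L^2(\R)$ by~\cite{Tsutsumi}. Harrop-Griffiths, Killip and Vi\c san~\cite{HKV} proved that its flow extends continuously from $\cS(\R)$ to $H^s(\R)$ for every $s>-\frac12$. For $s\le-\frac12$ there is norm inflation~\cite{CCT,Kishimoto,Oh}, which rules out continuous dependence but leaves open whether a given initial value has a solution. Existence can really fail for this equation: see Guo and Oh~\cite{GuoO} for the circle, slightly below $L^2$. We prove that on the line it holds throughout $H^s(\R)$ when $s<-\frac12$.

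The third question is uniqueness. On the circle, nonuniqueness is known for generalized solutions, by Christ~\cite{Christ}, and for singular solutions, by Peng~\cite{Peng}. For the Korteweg--de Vries equation, Cohen and Kappeler~\cite{CohenK} used inverse scattering to find a nontrivial smooth solution with zero initial value on part of the half-plane $t>0$. Our solutions are smooth on the whole half-plane, and nonuniqueness occurs for every initial value, including $0$.

To state the main result, we let $\jx=(1+x^2)^{1/2}$ and denote by $H^s_\kappa$ the space with norm
\begin{equation*}
\|f\|_{s,\kappa}=\|\jx^{-\kappa}f\|_{H^s(\R)} .
\end{equation*}
Each $H^s_\kappa$ is continuously embedded in $\cS'(\R)$, and the union of these spaces is $\cS'(\R)$.

\begin{theorem} \label{eMain1}
Let $u_0\in\cS'(\R)$. There exist $s_0\in\R$, $\kappa,L>0$, and infinitely many solutions $u\in C^\infty((0,\infty)\times\R)$ of~\eqref{NLS} with the following properties.
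\begin{enumerate}[{\rm (i)}]
\item \label{eMain1:1} There is a constant $C$, depending on $u$, such that for all $t>0$ and $x\in\R$
\begin{equation*}
|u(t,x)|\le C\Bigl(1+\frac{1+|x|}{t}\Bigr)^L .
\end{equation*}
\item \label{eMain1:2} $u\in C^1([0,\infty),H^{s_0}_\kappa)$, $u(0)=u_0$, and
\begin{equation*}
\sup_{t>0}\bigl(\|u(t)\|_{s_0,\kappa}+\||u(t)|^2u(t)\|_{s_0,\kappa}\bigr)<\infty .
\end{equation*}
\end{enumerate}
In particular, \eqref{NLS} has infinitely many solutions in the class~\eqref{fKPV}.
\end{theorem}

Our solutions do not resemble~\eqref{fSS}. They oscillate on infinitely many scales, and the idea behind them is as follows. The soliton
\begin{equation} \label{fSol}
2\beta\sech(2\beta x)e^{4i\beta^2t}
\end{equation}
is weakly close to $\pi e^{4i\beta^2t}\delta$ when $\beta$ is large. (Concentration of solitons to a Dirac mass was used to prove ill-posedness in~\cite{BPS}.) The rapid rotation of the phase prevents convergence. Consider instead a breather, i.e. a bound state of two solitons, with frequencies $\omega$ and $2\omega$. The interaction of the two solitons creates the frequency $0$, and it turns out that the integral of the breather has a nonzero time average. Next, place many very narrow copies of this breather side by side, with suitable shifts in time. The oscillating parts cancel, and what remains is a Dirac mass {\it at rest}. Moreover, such a row of breathers is almost transparent to any solution of much lower frequency.

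We can thus add a prescribed combination of Dirac masses to a multisoliton, up to a small error, and obtain another multisoliton. We use this repeatedly to correct the initial value. Each correction is sent to spatial infinity faster than the previous one, so that the limit is smooth for $t>0$.

The tools are classical. We use the dressing method of Zakharov and Shabat~\cite{ZS1,ZS2}, its interpretation as a factorization problem on a circle (see~\cite{TerngU,BilmanM}), and the digit sum construction of Prouhet~\cite{Prouhet}. An iteration which removes errors by passing to ever higher frequencies was used for the Schr\"odinger equation in~\cite{Christ}. In our iteration every approximation is an exact solution, and only the initial value is in error.

If we give up the pointwise bound, the same method yields solutions in the usual Sobolev spaces, with no loss in the exponent.

\begin{theorem} \label{eMain2}
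Let $s<-\frac12$ and $u_0\in H^s(\R)$. There exist infinitely many solutions
\begin{equation*}
u\in C([0,\infty),H^s(\R))\cap C^1([0,\infty),H^{s-4}(\R))\cap C^\infty((0,\infty)\times\R)
\end{equation*}
of~\eqref{NLS} with $u(0)=u_0$. Each of them is the limit in $H^s(\R)$, uniformly on bounded time intervals, of a sequence of solutions in $C^\infty(\R,\cS(\R))$. Moreover, given $T,\varepsilon>0$ and any $w\in C([0,T],H^s(\R))$ with $w(0)=u_0$, one can choose $u$ so that $\|u(t)-w(t)\|_{H^s}\le\varepsilon$ on $[0,T]$.
\end{theorem}

\begin{remark}
\begin{enumerate}[{\rm (i)}]
\item In Theorem~\ref{eMain2}, $|u|^2u$ extends to an element of $C([0,\infty),H^{s-4}(\R))$, so that $u$ satisfies Duhamel's formula starting from $t=0$.
\item Theorem~\ref{eMain2} is false for $s>-\frac12$, since in that range a limit of Schwartz solutions is determined by its initial value~\cite[Theorem~1.1]{HKV}. We make no claim about continuity into $H^{-1/2}(\R)$.
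\item We do not assert that $u(t)$ is bounded in $x$, nor that $|u|^3$ is locally integrable up to $t=0$. The proofs rely on solitons and do not cover the defocusing equation, for which the alternative of~\cite{KPV} also holds.
\end{enumerate}
\end{remark}

In Section~\ref{sProof} we state two propositions on multisolitons and deduce Theorem~\ref{eMain1} from them. They are proved in Sections~\ref{sMulti} to~\ref{sAdd}. Theorem~\ref{eMain2} is proved in Section~\ref{sHs}, and Appendix~\ref{sMean} contains the computation showing that the breather has nonzero mean.

\section{Proof of Theorem~\ref{eMain1}} \label{sProof}

The multisolitons of~\eqref{NLS} are defined in Section~\ref{sMulti}. They include $0$ and the functions~\eqref{fSol}. A multisoliton $v$ is built from finitely many points $z_j$ of the upper half-plane, and we call
\begin{equation*}
\Lambda(v)=\sum_j(1+|z_j|)
\end{equation*}
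its size. We write $\nabla^j$ for any derivative of order $j\ge0$ in time and space. For $V\in\R$, a function $v(t,x)$ and a distribution $f(x)$, we set
\begin{equation*}
\Gamma_Vv(t,x)=e^{i(Vx/2-V^2t/4)}v(t,x-Vt),\qquad f_V(t)=e^{iV^2t/4}f(\cdot-Vt).
\end{equation*}
The first proposition gathers standard facts, see Section~\ref{sMulti}.

\begin{proposition} \label{eBasic}
Every multisoliton $v$ belongs to $C^\infty(\R,\cS(\R))$, solves~\eqref{NLS}, and satisfies
\begin{equation} \label{fPoint}
|\partial_t^l\partial_x^jv|\le C_{l,j}\Lambda(v)^{1+2l+j}\quad\text{on }\R^2 .
\end{equation}
The function $v(t,-x)$ is a multisoliton of size $\Lambda(v)$, and $\Gamma_Vv$ is a multisoliton of size at most $(1+|V|/4)\Lambda(v)$.
\end{proposition}

Given an integer $m\ge1$, let $\cM_m$ be the set of measures $\sum_{a=1}^mc_a\delta_{x_a}$ with $x_a\in\R$, $c_a\in\C$ and $|c_a|\le m$. The next proposition is the core of the paper. It is proved in Section~\ref{sAdd}.

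\begin{proposition} \label{eKey}
Let $s<-\frac12$. There exist integers $K,m_*\ge2$ and constants $C_j$ with the following property. Suppose that $m\ge m_*$, that $|V|\le m$, that $v$ is a multisoliton with $\Lambda(v)\le m$, and that $\mu\in\cM_m$ is supported in $[x_*,\infty)$. Then there is a multisoliton $u$ with $\Lambda(u)\le m^K$ such that
\begin{gather}
\|u-v-\mu_V\|_{H^s}+\|\partial_t(u-v-\mu_V)\|_{H^{-4}}\le\frac1m\quad\text{for }0\le t\le e^{m/2}, \label{fKey1}\\
|\nabla^j(u-v)|\le C_je^{-m}\quad\text{for }x\le x_*+Vt-1,\ j\ge0 . \label{fKey2}
\end{gather}
\end{proposition}

We will move every point mass away from the origin. Fix a smooth function $\chi^+:\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $\chi^-=1-\chi^+$ and
\begin{equation*}
\cT_Vf=(\chi^+f)_V+(\chi^-f)_{-V},
\end{equation*}
so that $\cT_Vf(0)=f$. If $\kappa\ge0$, the functions $\chi^\pm(x)\jx^\kappa\langle x\pm a\rangle^{-\kappa}$ and each of their derivatives are bounded uniformly in $a\ge0$. Hence for $t\ge0$ and $V\ge1$
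\begin{equation} \label{fTV}
\|\cT_Vf(t)\|_{s,\kappa}\le C\|f\|_{s,\kappa},\qquad \|\partial_t\cT_Vf(t)\|_{s-4,\kappa}\le CV^2\|f\|_{s,\kappa},
\end{equation}
where $C$ depends only on $s$ and $\kappa$.

\begin{lemma} \label{eStep}
Let $s,K,m_*$ be as in Proposition~$\ref{eKey}$. Let $m\ge m_*$, $1\le V\le m$, $\mu\in\cM_m$, and let $v$ be a multisoliton with $\Lambda(v)\le m$. There is a multisoliton $u$ with $\Lambda(u)\le m^{K^2}$ such that
\begin{gather}
\|u-v-\cT_V\mu\|_{H^s}+\|\partial_t(u-v-\cT_V\mu)\|_{H^{-4}}\le\frac2m\quad\text{for }0\le t\le e^{m/2}, \label{fStep1}\\
|\nabla^j(u-v)|\le2C_je^{-m}\quad\text{for }|x|\le Vt-2,\ j\ge0 . \label{fStep2}
\end{gather}
If $\kappa\ge1$, then for all $t\ge0$, with $C$ depending only on $s$ and $\kappa$,
\begin{equation} \label{fStep3}
\|u-v\|_{s,\kappa}+\|\partial_t(u-v)\|_{s-4,\kappa}\le C\Bigl(V^2\|\mu\|_{s,\kappa}+\frac1m\Bigr).
\end{equation}
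\end{lemma}

\begin{proof}
Apply Proposition~\ref{eKey} to $v$ and $\chi^+\mu$, with $x_*=-1$. After the reflection $x\mapsto-x$, apply it again to the resulting multisoliton and $\chi^-\mu$, with $m^K$ in place of $m$. This gives~\eqref{fStep1} and~\eqref{fStep2}.

For $t\le e^{m/2}$, \eqref{fStep3} follows from~\eqref{fStep1} and~\eqref{fTV}. For $t\ge e^{m/2}$, we use~\eqref{fStep2} where $|x|\le e^{m/2}-2$ and~\eqref{fPoint} elsewhere. For $l=0,1$ we obtain
\begin{equation*}
\|\jx^{-1}\partial_t^l(u-v)\|_{L^2}\le Ce^{-m}+Cm^{3K^2}e^{-m/4}\le C/m ,
\end{equation*}
which again implies~\eqref{fStep3}.
\end{proof}

We also need a rate of approximation by elements of $\cM_m$.

\begin{lemma} \label{eDisc}
Let $s\le-1$, $\kappa\ge2$ and $\alpha=\frac1{12(\kappa-s)}$. For all sufficiently large $m$ and all $r$ with $\|r\|_{s+1,\kappa-1}\le m^\alpha$, there exists $\mu\in\cM_m$ such that $\|r-\mu\|_{s,\kappa}\le m^{-\alpha}$.
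\end{lemma}

\begin{proof}
Let $f=\jx^{1-\kappa}r$ and $\lambda=m^{3\alpha}$, and let $f^\lambda$ be the part of $f$ with frequencies in $[-\lambda,\lambda]$. Then $\|f-f^\lambda\|_{H^s}\le m^\alpha/\lambda$ and $\|f^\lambda\|_{L^2}\le C\lambda^{-s-1}m^\alpha$. Fix $\chi\in C^\infty_c(-2,2)$ equal to $1$ on $[-1,1]$, and set $\psi=\chi(x/\lambda)\jx^{\kappa-1}f^\lambda$. The function $\jx^{-1}(1-\chi(x/\lambda))$ and each of its derivatives are $O(1/\lambda)$. Therefore
\begin{equation*}
\|r-\psi\|_{s,\kappa}\le Cm^{-2\alpha},\qquad \|\psi\|_{L^1}\le C\lambda^{\kappa-s-1}=Cm^{1/4}/\lambda .
\end{equation*}
Divide $[-2\lambda,2\lambda]$ into $m$ equal intervals, and let $\mu$ place at the center of each one the integral of $\psi$ over it. For large $m$ we have $\mu\in\cM_m$. Since $H^1(\R)$ embeds in $C^{1/2}(\R)$, we also have $\|\psi-\mu\|_{H^{-1}}\le C(\lambda/m)^{1/2}\|\psi\|_{L^1}\le Cm^{-1/4}$. The lemma follows, because $2\alpha<\frac14$.
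\end{proof}

\begin{proof}[Proof of Theorem~$\ref{eMain1}$]
Choose $s\le-1$ and $\kappa\ge2$ such that $u_0\in H^{s+1}_{\kappa-1}$. Let $K$ and $\alpha$ be as above, and fix an integer $p$ with $\alpha p>K^2$. Let $v_0$ be any multisoliton, let $m_0$ be a large integer, and set
\begin{equation*}
m_{n+1}=m_n^p,\qquad V_0=1,\qquad V_{n+1}=m_n^{\alpha/4}.
\end{equation*}
We construct multisolitons $v_n$ such that, with $r_n=u_0-v_n(0)$,
\begin{equation} \label{fInd}
\Lambda(v_n)\le m_n,\qquad \|r_n\|_{s+1,\kappa-1}\le m_n^\alpha .
\end{equation}
This holds for $n=0$ if $m_0$ is large. Assuming~\eqref{fInd}, Lemma~\ref{eDisc} gives $\mu_n\in\cM_{m_n}$ with $\|r_n-\mu_n\|_{s,\kappa}\le m_n^{-\alpha}$. Let $v_{n+1}$ be given by Lemma~\ref{eStep} applied to $m_n,V_n,\mu_n,v_n$. Then $\Lambda(v_{n+1})\le m_n^{K^2}$, and by~\eqref{fPoint}
\begin{equation*}
\|r_{n+1}\|_{s+1,\kappa-1}\le\|u_0\|_{s+1,\kappa-1}+Cm_n^{K^2}\le m_n^{\alpha p},
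\end{equation*}
provided $m_0$ is large, independently of $n$. So~\eqref{fInd} holds for $n+1$.

Estimate~\eqref{fStep1} at $t=0$ gives
\begin{equation} \label{fRes}
\|r_{n+1}\|_{s,\kappa}\le Cm_n^{-\alpha},
\end{equation}
and hence $V_{n+1}^2\|\mu_{n+1}\|_{s,\kappa}\le Cm_n^{-\alpha/2}$. These numbers are summable. By~\eqref{fStep3}, $v_n$ converges in $H^s_\kappa$ and $\partial_tv_n$ converges in $H^{s-4}_\kappa$, uniformly on $[0,\infty)$. By~\eqref{fPoint}, the limits $u$ and $u_t$ are bounded in these spaces, and $u(0)=u_0$ by~\eqref{fRes}.

Since $V_n\to\infty$, any compact subset of $(0,\infty)\times\R$ lies in $\{|x|\le V_nt-2\}$ for all large $n$. Thus~\eqref{fStep2} shows that $v_n\to u$ in $C^\infty((0,\infty)\times\R)$. In particular $u$ is a classical solution of~\eqref{NLS}.

Given $t>0$ and $x\in\R$, let $n\ge1$ be the smallest integer with $V_n\ge(2+|x|)/t$. By~\eqref{fStep2} and~\eqref{fPoint},
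\begin{equation*}
|u(t,x)|\le|v_n(t,x)|+C\le Cm_{n-1}^{K^2}.
\end{equation*}
If $n\ge2$, then $m_{n-1}^{\alpha/(4p)}=V_{n-1}<(2+|x|)/t$. This proves Property~\eqref{eMain1:1} with $L=4pK^2/\alpha$. Property~\eqref{eMain1:2} holds with $s_0=s-4$, because $2|u|^2u=-iu_t-u_{xx}$.

Finally, \eqref{fStep2} applies at $(t,x)=(3,0)$ for every $n\ge0$, so that $|u(3,0)-v_0(3,0)|\le1$ if $m_0$ is large. Taking for $v_0$ the solitons~\eqref{fSol} with $\beta=2,4,6,\dots$, we obtain infinitely many different solutions.
\end{proof}

\section{Multisolitons} \label{sMulti}

We recall the construction of multisolitons, prove Proposition~\ref{eBasic}, and derive a formula for the superposition of two multisolitons of very different sizes.

All matrices in this section are $2\times2$, $|\cdot|$ is the operator norm, and $\sigma=\diag(1,-1)$. We write $h^\dg$ and $h^\od$ for the diagonal and off-diagonal parts of $h$. If $M(z)=I+M_{-1}z^{-1}+O(z^{-2})$ at infinity, we set
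\begin{equation*}
q(M)=2i(M_{-1})_{12},
\end{equation*}
so that $q(MM')=q(M)+q(M')$. A {\it set of data} is a finite family $S=(z_j,\ell_j)$, where the $z_j$ are distinct points with $\im z_j>0$ and the $\ell_j$ are complex lines through the origin of $\C^2$.

\begin{lemma} \label{eInterp}
For every set of data $S$ there is a unique rational matrix function $M=M[S]$, without poles in $\im z\ge0$, such that $M(\infty)=I$ and
\begin{equation} \label{fInterp}
M(z)M(\bar z)^*=I,\qquad \det M(z)=\prod_j\frac{z-z_j}{z-\bar z_j},\qquad M(z_j)\ell_j=0 .
\end{equation}
It is a product of factors
\begin{equation} \label{fBP}
I-\frac{z_j-\bar z_j}{z-\bar z_j}P_j,
\end{equation}
one for each $j$, where $P_j$ is an orthogonal projection of rank one depending smoothly on the lines. If $S'$ is a set of data with no point in common with $S$, then
\begin{equation} \label{fFact}
M[S\cup S']=M\bigl[(z_j,M[S'](z_j)\ell_j)\bigr]\,M[S'] .
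\end{equation}
\end{lemma}

\begin{proof}
To add a pair $(z_j,\ell_j)$ to the data of a matrix $M$, multiply $M$ on the left by~\eqref{fBP}, where $P_j$ projects onto $M(z_j)\ell_j$. This proves existence.

If $M$ has the stated properties, then $M^{-1}$ has a simple pole at $z_j$ whose residue has range $\ell_j$. So if $M'$ has them too, neither $M'M^{-1}$ nor its inverse has a pole in $\im z\ge0$. By the first identity in~\eqref{fInterp}, $M'M^{-1}$ has no pole at all, and so it equals $I$. Formula~\eqref{fFact} follows from uniqueness.
\end{proof}

Note that $M[S]$ is diagonal when every $\ell_j$ is a coordinate axis. Suppose next that $z_j=i\beta_j$ with $\beta_j>0$, and let $\ell_j=\C w_j$. The above description of the residues of $M^{-1}$, together with~\eqref{fInterp}, shows that
\begin{equation} \label{fLin}
M(z)=I-i\sum_l\frac{a_lw_l^*}{z+i\beta_l},\qquad\text{where}\qquad\sum_l\frac{w_l^*w_j}{\beta_j+\beta_l}\,a_l=w_j\quad\text{for all }j ,
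\end{equation}
with vectors $a_l\in\C^2$.

Now choose distinct points $z_j$ in the upper half-plane and constants $c_j\ne0$, and set
\begin{equation} \label{fLines}
\ell_j(t,x)=\C\binom{1}{c_je^{2i(z_jx+2z_j^2t)}},\qquad h(t,x,\cdot)=M[(z_j,\ell_j(t,x))],\qquad v=q(h).
\end{equation}
We call $v$ a {\it multisoliton} and $h$ its matrix. The following facts are classical, see~\cite{ZS1,ZS2} and~\cite[Part~I, Chapter~II]{FaddeevT}. The function $v$ belongs to $C^\infty(\R,\cS(\R))$, solves~\eqref{NLS}, and has mass $\|v(t)\|_{L^2}^2=4\sum_j\im z_j$. Moreover
\begin{equation} \label{fLax}
h_x=-iz[\sigma,h]+Qh,\qquad h_t=-2iz^2[\sigma,h]+\bigl(2zQ+i\sigma(Q_x-Q^2)\bigr)h,
\end{equation}
where $Q=i[\sigma,h_{-1}]=\bigl(\begin{smallmatrix}0&v\\-\bar v&0\end{smallmatrix}\bigr)$.

For $R\ge1$, let $\cA_R$ be the Banach algebra of matrix Laurent series $f=\sum_{k\in\mathbb Z}f_kz^k$ with norm $\|f\|=\sum_k|f_k|R^k$. The constants in the next two lemmas depend neither on $R$ nor on the multisoliton.

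\begin{lemma} \label{eBounds}
Let $h$ be the matrix of a multisoliton $v$, and let $R\ge\max\{1,4\Lambda(v)\}$. Then, in $\cA_R$,
\begin{gather}
\|h-I\|\le C\Lambda(v)/R,\qquad \|\partial_t^l\partial_x^jh\|\le C_{l,j}R^{2l+j}, \label{fB1}\\
\|h_t\|\le CR^2\|h^\od\|,\qquad \int_\R\|h^\od\|^2\,dx\le C . \label{fB2}
\end{gather}
\end{lemma}

\begin{proof}
The factor~\eqref{fBP} is within $4|z_j|/R$ of $I$, which gives the first estimate. Multiplication by $z$ has norm $R$. Moreover $|Q|\le2R\|h^\od\|$, and the same inequality holds between the derivatives of $Q$ and those of $h^\od$. The second estimate now follows from~\eqref{fLax} by induction. We also get $\|h_x\|\le CR\|h^\od\|$, hence $|Q_x|\le CR^2\|h^\od\|$, and the third estimate follows.

Let $r=R/2$. On the circle $|z|=r$, $|h|$ is bounded by an absolute constant and $\partial_xh^\od=-2iz\sigma h^\od+Qh^\dg$. For nonreal $z$, a bounded solution of this equation is given by convolution with an exponential kernel. Young's inequality yields
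\begin{equation*}
\|h^\od(t,\cdot,z)\|_{L^2}\le C\|v(t)\|_{L^2}/|\im z| .
\end{equation*}
The function $f=(1-r^2z^{-2})h^\od$ is holomorphic and bounded in $|z|\ge r$, and $|1-r^2z^{-2}|=2|\im z|/r$ when $|z|=r$. By Cauchy's formula for the coefficients of $f$,
\begin{equation*}
\|h^\od\|\le C\|f\|\le Cr^{-2}\int_{|z|=r}|\im z|\,|h^\od(z)|\,|dz| .
\end{equation*}
The $L^2$ norm in $x$ of the right-hand side is at most $C\|v(t)\|_{L^2}/R\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{eBasic}$]
Estimate~\eqref{fPoint} follows from~\eqref{fB1} with $R=4\Lambda(v)$. The symmetries follow from uniqueness in Lemma~\ref{eInterp}. Replacing $(z_j,c_j)$ by $(z_j-V/4,c_j)$ turns $h$ into $e^{i\phi\sigma/2}h(t,x-Vt,z+V/4)e^{-i\phi\sigma/2}$, where $\phi=Vx/2-V^2t/4$, and so turns $v$ into $\Gamma_Vv$. Replacing $(z_j,c_j)$ by $(-\bar z_j,1/\bar c_j)$ turns $h$ into $\sigma_1\overline{h(t,-x,-\bar z)}\sigma_1$, where $\sigma_1=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$. Since $h_{-1}^*=-h_{-1}$, this turns $v$ into $v(t,-x)$.
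\end{proof}

To use~\eqref{fFact}, we need to know how $q(M[S])$ changes when the lines are moved by a matrix function which is nearly constant on a disc containing the points $z_j$.

\begin{lemma} \label{eDress}
There is $\varepsilon_0>0$ such that for every $R\ge1$ there exists a smooth complex-valued function $F$ on
\begin{equation*}
\cO=\{(g,h)\in\cA_R\times\cA_R;\ \dist(g,\mathrm U(2))<\varepsilon_0,\ \|h-I\|<\varepsilon_0\}
\end{equation*}
with the following properties.
\begin{enumerate}[{\rm (i)}]
\item \label{eDress:1} For $j\ge0$, the supremum and the Lipschitz constant of the $j$-th differential of $F$ are at most $C_jR$.
\item \label{eDress:2} $F(g,h)=0$ if $g$ and $h$ are diagonal.
\item \label{eDress:3} Let $(g,h)\in\cO$. Suppose that $h=M[(z_j,\ell_j)]$ with $|z_j|<R$, and that $g$ is holomorphic near $\{|z|\le R\}$ with $g(z)g(\bar z)^*=I$. Then
\begin{equation*}
q\bigl(M[(z_j,g(z_j)\ell_j)]\bigr)=F(g,h).
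\end{equation*}
In particular, $F(I,h)=q(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection of $\cA_R$ onto the series with only negative powers. It has norm $1$. Let $g_0$ be the constant coefficient of $g$, and set $\omega=gh^{-1}g_0^{-1}-I$. If $\varepsilon_0$ is small, then $\|\omega\|\le\frac12$ on the $\varepsilon_0$-neighborhood of $\cO$. There the equation
\begin{equation} \label{fRH}
f+\Pi((I+f)\omega)=0
\end{equation}
has a unique solution $f\in\Pi\cA_R$, given by a Neumann series. The differentials of $f$ with respect to $(g,h)$ are bounded independently of $R$. We set $F=2i(f_{-1})_{12}$. Since $|f_{-1}|\le R\|f\|$, Property~\eqref{eDress:1} follows. If $g$ and $h$ are diagonal then so is $f$, which gives Property~\eqref{eDress:2}.

In the situation of~\eqref{eDress:3}, let $\tilde h=M[(z_j,g(z_j)\ell_j)]$. As in the proof of Lemma~\ref{eInterp}, $\tilde hgh^{-1}$ and its inverse are regular at each $z_j$, and hence at each $\bar z_j$. Thus $\tilde h(I+\omega)$ is holomorphic in $|z|\le R$. This means that $f=\tilde h-I$ solves~\eqref{fRH}.
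\end{proof}

\section{Rows of breathers} \label{sRow}

From now on $\beta_1=1/2$ and $\beta_2=1/\sqrt2$, so that $4\beta_j^2=j$. In this section the variables $(t,x,z)$ are called $(\tau,y,\zeta)$. For $\vartheta\in\R$ we set
\begin{equation*}
\ell_j^\vartheta(\tau,y)=\C\binom1{e^{-i\vartheta-2\beta_jy-ij\tau}},\qquad \cB_\vartheta(\tau,y,\cdot)=M[(i\beta_j,\ell^\vartheta_j(\tau,y))_{j=1,2}].
\end{equation*}
Then $\cB_\vartheta=e^{i\vartheta\sigma/2}\cB_0e^{-i\vartheta\sigma/2}$, so that $q(\cB_\vartheta)=e^{i\vartheta}U$ with $U=q(\cB_0)$. The multisoliton $U$ is our breather. Both $U$ and $\cB_\vartheta$ are $2\pi$-periodic in $\tau$, and we check in Appendix~\ref{sMean} that
\begin{equation} \label{fGamma}
\gamma=\frac1{2\pi}\int_0^{2\pi}\int_\R U(\tau,y)\,dy\,d\tau\ne0 .
\end{equation}
Let
\begin{equation*}
b(\zeta)=\prod_{j=1}^2\frac{\zeta-i\beta_j}{\zeta+i\beta_j},\qquad \cB^+=\diag(b,1),\qquad \cB^-=\diag(1,b).
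\end{equation*}
We have $b(0)=1$, and this is the source of the transparency mentioned in the introduction. As $y\to\pm\infty$, the lines $\ell_j^\vartheta$ converge exponentially to a coordinate axis. Since $M$ depends smoothly on the lines,
\begin{equation} \label{fDecay}
|\nabla^j(\cB_\vartheta-\cB^\pm)|+|\nabla^jU|\le C_je^{-|y|}\qquad\text{for }\pm y\ge0,\ |\zeta|\le\tfrac14 ,
\end{equation}
and here derivatives with respect to $\zeta$ may also be included.

We now place many breathers side by side. The points of a set of data have to be distinct, so we dilate the breathers very slightly. Let $m$ be a large integer and set, for $1\le k\le n$,
\begin{gather}
n=2m^4,\qquad D=m^{10},\qquad \rho_k=1+ke^{-m}, \label{fPar}\\
b_k(\zeta)=b(\zeta/\rho_k),\qquad \Delta_k=\diag\Bigl(\prod_{l<k}b_l,\ \prod_{l>k}b_l\Bigr). \nonumber
\end{gather}
Let $y_k,\tau_k,\vartheta_k$ be real numbers with $y_{k+1}-y_k\ge D$. We write $d(y)=\min_k|y-y_k|$, we let $I_k$ be the interval on which $d(y)=|y-y_k|$, and we set
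\begin{equation*}
\cN_k(\tau,y,\zeta)=\cB_{\vartheta_k}\bigl(\rho_k^2\tau+\tau_k,\rho_k(y-y_k),\zeta/\rho_k\bigr)\Delta_k(\zeta).
\end{equation*}
Note that $q(\cN_k)=e^{i\vartheta_k}\rho_kU(\rho_k^2\tau+\tau_k,\rho_k(y-y_k))$.

\begin{lemma} \label{eRow}
For large $m$ there is a multisoliton, built on the $2n$ points $\zeta_{kj}=i\rho_k\beta_j$, whose matrix $\cN$ satisfies
\begin{equation*}
|\nabla^N(\cN-\cN_k)|+|\nabla^N(q(\cN)-q(\cN_k))|\le C_Ne^{-m}e^{-d(y)/2}
\end{equation*}
for all $N\ge0$, $\tau\in\R$, $y\in I_k$ and $|\zeta|\le\frac14$. The constant $C_N$ depends only on $N$.
\end{lemma}

\begin{proof}
The points $\zeta_{kj}$ lie in the segment $[i/2,i]$, at mutual distance at least $e^{-m}/2$. To $\zeta_{kj}$ we attach the line
\begin{equation*}
\Delta_k(\zeta_{kj})^{-1}\,\ell_j^{\vartheta_k}\bigl(\rho_k^2\tau+\tau_k,\rho_k(y-y_k)\bigr)=\C\binom1{E_{kj}(\tau,y)} ,
\end{equation*}
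which is of the form~\eqref{fLines}. This defines $\cN$. The diagonal entries of $\Delta_k(\zeta_{kj})$ have modulus between $(e^{-m}/4)^{2n}$ and $1$. Hence
\begin{equation} \label{fE}
\bigl|\log|E_{kj}|+2\rho_k\beta_j(y-y_k)\bigr|\le Cm^5 .
\end{equation}

Fix $k$ and a point $(\tau,y)$ with $y\in I_k$. Near this point we span the line of index $(l,j)$ either by $(1,\epsilon_{lj})^T$ with $\epsilon_{lj}=E_{lj}$, or by $(\epsilon_{lj},1)^T$ with $\epsilon_{lj}=1/E_{lj}$. We make the first choice if $l<k$ and the second if $l>k$. If $l=k$, we choose so that $|\epsilon_{kj}|\le1$ at the given point. In all cases $|\nabla^N\epsilon_{lj}|\le C_N|\epsilon_{lj}|$. For $l\ne k$ we have $|y-y_l|\ge\max\{D/2,d(y)\}$, so that by~\eqref{fE}
\begin{equation} \label{fEps}
|\epsilon_{lj}|\le e^{Cm^5-D/4-d(y)/2},\qquad l\ne k .
\end{equation}
If we replace the $\epsilon_{lj}$ with $l\ne k$ by $0$, the corresponding lines become coordinate axes, and their matrix is $\Delta_k$. By~\eqref{fFact}, this replacement turns $\cN$ into $\cN_k$.

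It remains to control the dependence of $\cN$ on the $\epsilon_{lj}$. The matrix of the linear system in~\eqref{fLin} is the entrywise product of a Gram matrix with diagonal entries $\ge1$ and of the Cauchy matrix $\Theta=(1/(\beta+\beta'))$, where $\beta,\beta'$ run through the numbers $\rho_l\beta_j$. The matrix $\Theta$ is positive definite, being the Gram matrix of the functions $e^{-\beta x}$ on $(0,\infty)$. Its trace is at most $2n$, and
\begin{equation*}
\det\Theta=\prod_\beta\frac1{2\beta}\prod_{\beta<\beta'}\Bigl(\frac{\beta-\beta'}{\beta+\beta'}\Bigr)^2\ge e^{-Cm^9}.
\end{equation*}
So its smallest eigenvalue is at least $e^{-Cm^9}$. By Schur's product theorem the same lower bound holds for the matrix of the system, whatever the values of the $\epsilon_{lj}$.

Consequently, on the set $|\epsilon_{lj}|\le1$, the derivatives of order at most $N+1$ of $\cN(\zeta)$ and $q(\cN)$ with respect to the real and imaginary parts of the $\epsilon_{lj}$ are bounded by $e^{C_Nm^9}$. By~\eqref{fEps} and the mean value theorem, the quantity to be estimated is at most $e^{C_Nm^9-m^{10}/4-d(y)/2}$. The lemma follows.
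\end{proof}

\section{Adding point masses to a multisoliton} \label{sAdd}

Here we prove Proposition~\ref{eKey}. It suffices to do so for $-1\le s<-\frac12$. We fix $0<\theta<-s-\frac12$ and an integer $K_0\ge63/\theta$, and in addition to~\eqref{fPar} we set
\begin{equation*}
\eta=m^{K_0},\qquad R=m^3 .
\end{equation*}
All constants depend only on $s$ and on the order of differentiation, and $m$ is large in terms of $s$. A quantity is called {\it negligible} if it is $O(m^{-N})$ for every $N$. The norm $\|\cdot\|$ is that of $\cA_R$.

We first treat masses at rest. Let $v$ be a multisoliton with $\Lambda(v)\le m^2$, and let $\mu\in\cM_m$ be supported in $[x_*,\infty)$. We construct a multisoliton $u$ with $\Lambda(u)\le m^{K_0+5}$ such that
\begin{gather}
\|u-v-\mu\|_{H^s}+\|u_t-v_t\|_{H^{-4}}\le m^{-10}\quad\text{for }0\le t\le e^{m/2}, \label{fRest1}\\
|\nabla^j(u-v)|\le C_je^{-\eta/4}\quad\text{for }x\le x_*-1,\ j\ge0 . \label{fRest2}
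\end{gather}

\subsection{Definition of $u$}
By~\eqref{fGamma}, every complex number of modulus at most $m$ is the sum of two numbers of modulus $m^3|\gamma|$. So we may write
\begin{equation*}
\mu=m^3\gamma\sum_{a=1}^{2m}e^{i\varphi_a}\delta_{x_a},\qquad x_*\le x_1\le\dots\le x_{2m}.
\end{equation*}
We use $m^3$ breathers for each term. Every $k\in\{1,\dots,n\}$ can be written uniquely as
\begin{equation*}
k=k_a+\nu,\qquad k_a=1+(a-1)m^3,\qquad \nu=\nu_0+\nu_1m+\nu_2m^2,
\end{equation*}
with $1\le a\le2m$ and $\nu_0,\nu_1,\nu_2\in\{0,\dots,m-1\}$. Let $\cN$ be given by Lemma~\ref{eRow} with
\begin{equation} \label{fDigits}
y_k=\eta x_a+kD,\qquad \vartheta_k=\varphi_a,\qquad \tau_k=\frac{2\pi}m(\nu_0+\nu_1+\nu_2).
\end{equation}
The choice of $\tau_k$ will be used through the following fact. If $f$ is smooth, $2\pi$-periodic and of mean zero, then its Fourier series shows that for $N\ge2$
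\begin{equation} \label{fSum}
\Bigl|\sum_{l=0}^{m-1}f\Bigl(\tau+\frac{2\pi l}m\Bigr)\Bigr|\le Cm^{1-N}\|f^{(N)}\|_{L^\infty}.
\end{equation}

From now on, the two sets of variables are related by
\begin{equation*}
\tau=\eta^2t,\qquad y=\eta x,\qquad \zeta=z/\eta ,
\end{equation*}
and $d$ stands for $d(\eta x)$. As a function of $(t,x,z)$, $\cN$ is the matrix of the multisoliton $W(t,x)=\eta\,q(\cN)(\tau,y)$. Here and below $q(\cN)$ is computed in the variable $\zeta$, as in Section~\ref{sRow}. The points of $W$ have modulus between $\eta/2$ and $\eta$. We set
\begin{equation*}
\Delta=\diag\Bigl(1,\prod_{l=1}^nb_l(\zeta)\Bigr),\qquad g=\cN\Delta^{-1},
\end{equation*}
and regard these as functions of $z$.

Let $(z_j,\ell_j(t,x))$ be the data of $v$, and let $h$ be its matrix. We define $u$ as the multisoliton whose data are those of $W$ together with the pairs $(z_j,\Delta(z_j)^{-1}\ell_j(t,x))$. Its size is at most $m^2+2n(1+\eta)\le m^{K_0+5}$.

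The function $g$ is a product of $4n$ factors of the form~\eqref{fBP} or their inverses. Each of them is within $CR/\eta$ of its value at $z=0$, which is unitary. Moreover $\|h-I\|\le C/m$ by~\eqref{fB1}. Hence $(g,h)\in\cO$, and~\eqref{fFact} and Lemma~\ref{eDress} give
\begin{equation} \label{fSuper}
u=W+F(g,h),\qquad v=F(I,h).
\end{equation}
Differentiating in time, we obtain
\begin{equation} \label{fSplit}
u_t-v_t=\Phi+\bigl(\partial_hF(g,h)-\partial_hF(I,h)\bigr)h_t,\qquad \Phi=W_t+\partial_gF(g,h)g_t .
\end{equation}

\subsection{Transparency}
Since $b(0)=1$, we have
\begin{equation} \label{fLog}
\|\log b\|+\|\log b_l\|\le CR/\eta,\qquad \|\log b_l-\log b\|\le Cne^{-m}.
\end{equation}
In particular, $\Delta^{-1}$ and
\begin{equation*}
\Delta_k\Delta^{-1}=\diag\Bigl(\prod_{l<k}b_l,\ \prod_{l\le k}b_l^{-1}\Bigr)
\end{equation*}
are within $CnR/\eta$ of $I$. Note also that a function holomorphic on $|\zeta|\le\frac14$ has norm at most twice its supremum there.

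For $y\in I_k$ with $\pm(y-y_k)\ge0$, let $g^\circ=\cB^\pm(\zeta/\rho_k)\Delta_k\Delta^{-1}$. This matrix is diagonal, and Lemma~\ref{eRow} and~\eqref{fDecay} give
\begin{equation} \label{fDiag}
\|g-g^\circ\|\le Ce^{-d/2},\qquad \|g^\circ-I\|\le CnR/\eta .
\end{equation}
If $x\le x_*-1$, then $y\le y_1-\eta$, so that $g^\circ=I$ and $d\ge\eta$. In this region the same two results give
\begin{equation*}
\|\nabla^j(g-I)\|+|\nabla^jW|\le C_j\eta^{2j+1}e^{-\eta/2}
\end{equation*}
for derivatives in $(t,x)$. Together with~\eqref{fSuper}, \eqref{fB1} and Lemma~\ref{eDress}~\eqref{eDress:1}, this proves~\eqref{fRest2}.

We return to arbitrary $x$. By Lemma~\ref{eDress}~\eqref{eDress:2}, $F(g^\circ,h^\dg)=F(I,h^\dg)=0$. The bound on the second differential of $F$ therefore yields
\begin{equation*}
|F(g^\circ,h)-F(I,h)|\le CR\|g^\circ-I\|\,\|h^\od\| .
\end{equation*}
Also $|F(g,h)-F(g^\circ,h)|\le CR\|g-g^\circ\|$, and the term following $\Phi$ in~\eqref{fSplit} is at most $CR\|g-I\|\,\|h_t\|$. Using~\eqref{fDiag} and~\eqref{fB2}, we obtain
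\begin{equation*}
|u-v-W|+|u_t-v_t-\Phi|\le CR^3\Bigl(e^{-d/2}+\frac{nR}\eta\|h^\od\|\Bigr).
\end{equation*}
Since $\int e^{-d}dx\le2n/\eta$, another use of~\eqref{fB2} shows that for all $t$
\begin{equation} \label{fSlow}
\|u-v-W\|_{L^2}+\|u_t-v_t-\Phi\|_{L^2}\le Cm^{16}\eta^{-1/2}.
\end{equation}

\subsection{The point masses}
Fix $0\le t\le e^{m/2}$. Then $|(\rho_k^2-1)\tau|\le Cn\eta^2e^{-m/2}$, which allows us to replace the $\rho_k$ by $1$. For {\it real} $k\in[1,n]$, define
\begin{equation*}
G_a(\tau',y',k)=\cB_{\varphi_a}(\tau',y',\zeta)\diag\bigl(b(\zeta)^{k-1},b(\zeta)^{-k}\bigr)\in\cA_R .
\end{equation*}
This function of $z$ is within $CnR/\eta$ of a constant unitary matrix. Let now $k=k_a+\nu$ be an integer and let $y\in I_k$. By Lemma~\ref{eRow}, \eqref{fDecay} and~\eqref{fLog},
\begin{equation} \label{fModel}
\begin{gathered}
\|g-G_a\|\le e^{-m/3},\\
\|\partial_\tau(g-G_a)\|+\sum_{l=0}^1\bigl|\partial_\tau^l\bigl(q(\cN)-e^{i\varphi_a}U\bigr)\bigr|\le e^{-m/3}e^{-d/2},
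\end{gathered}
\end{equation}
where $G_a$ and $U$ are evaluated at $\tau'=\tau+\tau_k$ and $y'=y-y_k$. In terms of $y'$, the point $x$ equals
\begin{equation*}
X=x_a+\frac{kD+y'}\eta .
\end{equation*}

We compute the Fourier transform of $W$ by splitting the integral over the intervals $I_k$. On $I_k$ we use~\eqref{fModel} and then extend the integral to $y'\in\R$, which costs $O(e^{-D/2})$. Up to a negligible error, uniformly in $\xi$,
\begin{equation*}
\int_\R W(t,x)e^{-i\xi x}dx=\sum_{a,\nu}e^{i\varphi_a}\int_\R U(\tau+\tau_k,y')e^{-i\xi X}dy' .
\end{equation*}
Since $|e^{-i\xi X}-e^{-i\xi x_a}|\le2(|\xi|(nD+|y'|)/\eta)^\theta$, replacing $X$ by $x_a$ changes the sum by at most $Cm^{18}\eta^{-\theta}|\xi|^\theta$. We then sum over $\nu_0$, applying~\eqref{fSum} to $f=\int U(\cdot,y')dy'-\gamma$. Up to a negligible error the sum becomes $m^3\gamma\sum_ae^{i\varphi_a}e^{-i\xi x_a}$, which is the Fourier transform of $\mu$. As $s+\theta<-\frac12$, we conclude that
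\begin{equation} \label{fMass}
\|W-\mu\|_{H^s}\le Cm^{18}\eta^{-\theta}.
\end{equation}

\subsection{Cancellation of the fast oscillations}
It remains to estimate $\Phi$. A single breather contributes a term of order $\eta^2$, so we need cancellation to third order. Keep $t$ fixed, and let $\psi$ be a function whose derivatives of order at most $3$ are bounded by $1$. We have
\begin{equation*}
\int_\R\Phi\psi\,dx=\eta^2\int_\R\Bigl(\partial_\tau q(\cN)+\frac1\eta\partial_gF(g,h)\partial_\tau g\Bigr)\psi(y/\eta)\,dy .
\end{equation*}
Using~\eqref{fModel} on each $I_k$ and extending the integrals as before, we see that, up to a negligible error,
\begin{equation} \label{fPhi}
\int_\R\Phi\psi\,dx=\eta^2\sum_{a,\nu}H_a(\tau+\tau_k,k),
\end{equation}
where $k=k_a+\nu$ and
\begin{equation*}
H_a(\tau',k)=\int_\R\frac{\partial}{\partial\tau'}\Bigl[e^{i\varphi_a}U(\tau',y')+\frac1\eta F\bigl(G_a(\tau',y',k),h(t,X)\bigr)\Bigr]\psi(X)\,dy' .
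\end{equation*}
In this formula $t$ is frozen and $\tau'$ is a free variable. Thus $H_a$ is $2\pi$-periodic in $\tau'$, with mean zero. It is defined for all real $k\in[1,n]$, and we claim that
\begin{equation} \label{fH}
|\partial_{\tau'}^N\partial_k^jH_a|\le C_N(RD/\eta)^j,\qquad N\ge0,\quad 0\le j\le3 .
\end{equation}
Indeed, $\|\partial_{\tau'}^N\partial_k^jG_a\|\le C_N(R/\eta)^j$ by~\eqref{fLog}, and by~\eqref{fDecay} there is an additional factor $e^{-|y'|}$ if $N\ge1$. Next, $\|\partial_k^j[h(t,X)]\|\le C(RD/\eta)^j$ by~\eqref{fB1}, and $|\partial_k^j[\psi(X)]|\le(D/\eta)^j$. The differentials of $F/\eta$ are bounded. Finally, every term of the differentiated integrand contains a $\tau'$-derivative of $U$ or of $G_a$, and hence a factor $e^{-|y'|}$. This proves~\eqref{fH}.

Since $0\le\nu<m^3$ and $m^3RD=m^{16}$, Taylor's formula in $k$ gives
\begin{equation*}
H_a(\tau',k_a+\nu)=\sum_{j=0}^2\nu^jH_{aj}(\tau')+O(m^{48}\eta^{-3}).
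\end{equation*}
The $H_{aj}$ are periodic, have mean zero, and satisfy $|H_{aj}^{(N)}|\le C_N$. Expand $\nu^j=(\nu_0+\nu_1m+\nu_2m^2)^j$ into monomials in the digits. Each monomial is at most $m^6$, and since $j\le2$ it is independent of at least one of the three digits. We sum over that digit first. By~\eqref{fDigits} and~\eqref{fSum}, the result is negligible. So only the Taylor remainders matter in~\eqref{fPhi}, and they contribute at most $Cnm^{48}/\eta$. As $H^4(\R)$ embeds in the functions with three bounded derivatives,
\begin{equation} \label{fFast}
\|\Phi\|_{H^{-4}}\le Cm^{52}/\eta .
\end{equation}
By~\eqref{fSlow}, \eqref{fMass} and~\eqref{fFast}, the left-hand side of~\eqref{fRest1} is at most $Cm^{52}\eta^{-\theta}\le Cm^{-11}$. This proves~\eqref{fRest1}.

\subsection{Moving masses}
Let $v$, $\mu$ and $V$ be as in Proposition~\ref{eKey}. The multisoliton $\tilde v=\Gamma_{-V}v$ has size at most $m^2$. The measure $\tilde\mu=e^{-iVx/2}\mu$ belongs to $\cM_m$, and $\Gamma_V\tilde\mu=\mu_V$. Let $\tilde u$ be given by the above construction for $\tilde v$ and $\tilde\mu$, and set $u=\Gamma_V\tilde u$. Then $\Lambda(u)\le m^K$ with $K=K_0+6$.

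With $w=\tilde u-\tilde v-\tilde\mu$, we have
\begin{equation*}
u-v-\mu_V=\Gamma_Vw,\qquad \partial_t\Gamma_Vw=\Gamma_V\bigl(w_t-Vw_x-\tfrac i4V^2w\bigr).
\end{equation*}
Multiplication by $e^{iVx/2}$ has norm at most $Cm^4$ on $H^s$ and on $H^{-4}$. So~\eqref{fRest1} bounds the left-hand side of~\eqref{fKey1} by $Cm^{-4}\le1/m$. Likewise, \eqref{fRest2} implies~\eqref{fKey2}. This completes the proof of Proposition~\ref{eKey}.

\section{Initial values in $H^s$} \label{sHs}

We now prove Theorem~\ref{eMain2}. The following lemma provides the starting point of the iteration.

\begin{lemma} \label{eDense}
If $s<-\frac12$ and $T>0$, the multisolitons are dense in $C([0,T],H^s(\R))$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be their closure. Letting $m\to\infty$ in Proposition~\ref{eKey}, we see that $\mathcal C+\mu_V\subset\mathcal C$ for every $V\in\R$ and every finite combination $\mu$ of Dirac masses. Such combinations are dense in $H^s(\R)$, because the dual space $H^{-s}(\R)$ consists of continuous functions. Since $0\in\mathcal C$, it follows that $\mathcal C$ contains the closed linear span $\mathcal L$ of all the $f_V$ with $f\in H^s(\R)$ and $V\in\R$.

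Let $\mathcal Z$ be the space of functions whose Fourier transform lies in $C^\infty_c(\R\setminus\{0\})$. For $f\in\mathcal Z$, the $j$-th derivative of $f_V$ with respect to $V$ at $V=0$ belongs to $\mathcal L$. It has the form $(-t)^jf^{(j)}+\sum_{l<j}t^l\psi_l$ with $\psi_l\in\mathcal Z$. Differentiation maps $\mathcal Z$ onto itself, so by induction $t^j\mathcal Z\subset\mathcal L$ for all $j\ge0$. These functions span a dense subspace of $C([0,T],H^s(\R))$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{eMain2}$]
Let $T$, $\varepsilon$ and $w$ be as in the statement. By Lemma~\ref{eDense}, there is a multisoliton $v_0$ with $\|v_0-w\|_{H^s}\le\varepsilon$ on $[0,T]$. We construct multisolitons $v_n$ such that $r_n=u_0-v_n(0)$ satisfies $\|r_n\|_{H^s}\le8^{-n}\varepsilon$.

Given $v_n$, choose a finite combination $\mu_n$ of Dirac masses with $\|r_n-\mu_n\|_{H^s}\le8^{-n-2}\varepsilon$, and let $V_n=2^n$. Then choose $m_n\ge\max\{m_*,V_n,\Lambda(v_n)\}$ so large that
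\begin{equation*}
\mu_n\in\cM_{m_n},\qquad e^{m_n/2}\ge T+n,\qquad 2/m_n\le8^{-n-2}\varepsilon .
\end{equation*}
Let $v_{n+1}$ be given by Lemma~\ref{eStep}. Estimate~\eqref{fStep1} at $t=0$ shows that $\|r_{n+1}\|_{H^s}\le8^{-n-1}\varepsilon$. Moreover, \eqref{fStep1} and~\eqref{fTV} with $\kappa=0$ give, on $[0,T+n]$,
\begin{equation*}
\|v_{n+1}-v_n\|_{H^s}\le C8^{-n}\varepsilon,\qquad \|\partial_t(v_{n+1}-v_n)\|_{H^{s-4}}\le C2^{-n}\varepsilon ,
\end{equation*}
where $C$ depends only on $s$.

Thus $v_n$ converges, uniformly on bounded time intervals, to a function $u$ in $C([0,\infty),H^s)\cap C^1([0,\infty),H^{s-4})$. It satisfies $u(0)=u_0$ and $\|u-w\|_{H^s}\le C\varepsilon$ on $[0,T]$. By~\eqref{fStep2} the convergence also holds in $C^\infty((0,\infty)\times\R)$, so $u$ is a smooth solution of~\eqref{NLS} there. Replacing $\varepsilon$ by $\varepsilon/C$ gives the last statement of the theorem. Since $w(T)$ can be prescribed arbitrarily, there are infinitely many such solutions.
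\end{proof}

\appendix

\section{The mean of the breather} \label{sMean}

We prove~\eqref{fGamma}. In~\eqref{fLin} take $w_j=(1,E_j)^T$ with $E_1=e^{-y-i\tau}$ and $E_2=e^{-\sqrt2y-2i\tau}$, and let $\xi_l$ be the first component of $a_l$. Then
\begin{equation*}
U=2(\xi_1\bar E_1+\xi_2\bar E_2),\qquad \sum_{l=1}^2\frac{1+\bar E_lE_j}{\beta_j+\beta_l}\,\xi_l=1\quad(j=1,2).
\end{equation*}
Cramer's rule gives
\begin{equation*}
U(\tau,y)=\frac{2\bigl(\sqrt2\cosh(y)\,e^{2i\tau}-\cosh(\sqrt2y)\,e^{i\tau}\bigr)}{A(y)-4\sqrt2\cos\tau},
\end{equation*}
where
\begin{equation*}
A(y)=(3-2\sqrt2)\cosh\bigl((\sqrt2+1)y\bigr)+(3+2\sqrt2)\cosh\bigl((\sqrt2-1)y\bigr)\ge6 .
\end{equation*}
Define $r=r(y)\in(0,1)$ by $r+1/r=A/(2\sqrt2)$. Since $A\ge6$, we have $r\le1/\sqrt2$. The expansion of the Poisson kernel reads
\begin{equation*}
\frac1{A-4\sqrt2\cos\tau}=\frac1{\sqrt{A^2-32}}\sum_{k\in\mathbb Z}r^{|k|}e^{ik\tau},
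\end{equation*}
and therefore
\begin{equation*}
\frac1{2\pi}\int_0^{2\pi}U(\tau,y)\,d\tau=\frac{2r\bigl(\sqrt2\,r\cosh y-\cosh(\sqrt2y)\bigr)}{\sqrt{A^2-32}} .
\end{equation*}
The right-hand side is negative for all $y\ne0$. Hence $\gamma<0$.

\begin{thebibliography}{99}

\bibitem{BanicaV} V. Banica and L. Vega, On the Dirac delta as initial condition for nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 25} (2008), 697--711.

\bibitem{BilmanM} D. Bilman and P.D. Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, Comm. Pure Appl. Math. {\bf 72} (2019), 1722--1805.

\bibitem{BPS} B. Birnir, G. Ponce and N. Svanstedt, The local ill-posedness of the modified KdV equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 13} (1996), 529--535.

\bibitem{BravinV} M. Bravin and L. Vega, On the one dimensional cubic NLS in a critical space, arXiv:2107.01934.

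\bibitem{Christ} M. Christ, Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation, arXiv:math/0503366.

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, Ill-posedness for nonlinear Schr\"odinger and wave equations, arXiv:math/0311048.

\bibitem{CohenK} A. Cohen and T. Kappeler, Nonuniqueness for solutions of the Korteweg--de Vries equation, Trans. Amer. Math. Soc. {\bf 312} (1989), 819--840.

\bibitem{DMV} E. Danesi, P. Merino and L. Vega, The binormal flow: a toy model for turbulence, arXiv:2610.13457.

\bibitem{FaddeevT} L.D. Faddeev and L.A. Takhtajan, {\it Hamiltonian methods in the theory of solitons}, Springer, Berlin, 1987.

\bibitem{GuoO} Z. Guo and T. Oh, Non-existence of solutions for the periodic cubic NLS below $L^2$, Int. Math. Res. Not. IMRN (2018), no.~6, 1656--1729.

\bibitem{GutierrezV} S. Guti\'errez and L. Vega, Self-similar solutions of the localized induction approximation: singularity formation, Nonlinearity {\bf 17} (2004), 2091--2136.

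\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi {\bf 12} (2024), Paper No.~e6.

\bibitem{KPV} C.E. Kenig, G. Ponce and L. Vega, On the ill-posedness of some canonical dispersive equations, Duke Math. J. {\bf 106} (2001), 617--633.

\bibitem{Kishimoto} N. Kishimoto, A remark on norm inflation for nonlinear Schr\"odinger equations, Commun. Pure Appl. Anal. {\bf 18} (2019), 1375--1402.

\bibitem{Kita} N. Kita, On the solution to nonlinear Schr\"odinger equation with superposed $\delta$-function as initial data, RIMS K\^oky\^uroku {\bf 1355} (2004).

\bibitem{Oh} T. Oh, A remark on norm inflation with general initial data for the cubic nonlinear Schr\"odinger equations in negative Sobolev spaces, Funkcial. Ekvac. {\bf 60} (2017), 259--277.

\bibitem{Peng} Q. Peng, Sharp non-uniqueness of singular solutions to the one-dimensional periodic cubic nonlinear Schr\"odinger equation, arXiv:2608.07866.

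\bibitem{Prouhet} E. Prouhet, M\'emoire sur quelques relations entre les puissances des nombres, C. R. Acad. Sci. Paris {\bf 33} (1851), 225.

\bibitem{TerngU} C.-L. Terng and K. Uhlenbeck, B\"acklund transformations and loop group actions, Comm. Pure Appl. Math. {\bf 53} (2000), 1--75.

\bibitem{Tsutsumi} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. {\bf 30} (1987), 115--125.

\bibitem{ZS1} V.E. Zakharov and A.B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Soviet Physics JETP {\bf 34} (1972), 62--69.

\bibitem{ZS2} V.E. Zakharov and A.B. Shabat, Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II, Funct. Anal. Appl. {\bf 13} (1979), 166--174.

\end{thebibliography}
\end{document}
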